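\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Alt}{Alt}

\title{Rigidity of conformal curvature under uniform convergence of metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if metrics of any signature converge uniformly and their Weyl tensors are bounded in $L^p$ for some $p>1$, then the Weyl tensors converge weakly to a limit that depends only on the limit metric. For a smooth limit metric it is the Weyl tensor of that metric. The same holds for the Cotton tensor in dimension three and, in Riemannian signature, for the half Weyl, Bach and obstruction tensors. Hence the Weyl energy is $C^0$ lower semicontinuous, and self-duality and Bach-flatness are $C^0$-closed. We also prove Kobayashi's conjectured inequality for the Weyl energy in a $C^0$ neighbourhood of the product metric on $S^2\times S^2$.
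\end{abstract}

\section{Introduction and main results}

We study smooth pseudo-Riemannian metrics $g_i$ on a manifold $M$ of dimension $n\ge3$ such that
\begin{equation}\label{eq:conv}
g_i\to g\quad\text{locally uniformly},
\end{equation}
where $g$ is a continuous nondegenerate metric. No derivative of $g_i$ is assumed to be bounded. Two questions arise: (i) which curvature conditions pass to the limit, and (ii) whether a local minimizer of a curvature energy still minimizes among metrics that are only uniformly close to it.

For Riemannian sectional curvature bounds and lower Ricci bounds, (i) is answered by their synthetic characterizations. Gromov \cite{gromov} discovered that lower scalar curvature bounds also survive \eqref{eq:conv}. Bamler \cite{bamler} gave a proof by the Ricci--DeTurck flow, and Burkhardt-Guim \cite{bg} used this flow to define such bounds for continuous metrics. In Lorentzian signature, Mondino, Ryborz and S\"amann \cite{mrs} recently obtained $C^0$ stability results for timelike Ricci bounds. The convergence theorems for the curvature tensor itself by LeFloch and Mardare \cite{lm}, Chen and Giron \cite{cg}, and Reintjes and Temple \cite{rt} assume bounds on the connections.

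These results do not cover conformal curvature. A bound on the Weyl tensor $W$ controls neither the connection nor the scalar curvature, and Ricci flow does not even preserve the condition $W=0$. That condition is accessible in Riemannian signature through the compactness of quasiregular maps \cite{im}. For nonzero conformal curvature, the regularity results of Liimatainen and Salo \cite{ls} and of Avalos, Cogo and Royo Abrego \cite{acr} start from metrics that already have derivatives, such as metrics in $W^{2,q}$ with $q>n/2$.

Our first result answers (i) for conformal curvature.

\begin{theorem}\label{thm:main}
Let $F$ be one of the following tensors.
\begin{enumerate}[(a)]
\item In any signature: the Weyl tensor ($n\ge4$), the Cotton tensor ($n=3$), or the full curvature tensor.
\item In Riemannian signature: $W^+$ or $W^-$ ($n=4$, $M$ oriented), or the Fefferman--Graham obstruction tensor ($n\ge4$ even), which is the Bach tensor for $n=4$.
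\item In Riemannian signature: any sum of irreducible components of the curvature tensor, except the scalar component alone.
\end{enumerate}
Let $g_i$ and $g_i'$ be smooth metrics that converge locally uniformly to the same continuous metric $g$. If $F(g_i)$ and $F(g_i')$ are bounded in $L^p_{\rm loc}$ for some $1<p<\infty$, then
\[
F(g_i)-F(g_i')\rightharpoonup0\quad\text{in }L^p_{\rm loc}.
\]
In particular, $F(g_i)\rightharpoonup F(g)$ if $g$ is smooth.
\end{theorem}

Thus a continuous metric that admits such an approximation has a well-defined tensor $F(g)\in L^p_{\rm loc}$, even if it has no weak derivative. Weak lower semicontinuity of norms gives the following consequence.

\begin{corollary}\label{cor}
Let $F$ be as in Theorem \ref{thm:main}, and let \eqref{eq:conv} hold with $g$ smooth.
\begin{enumerate}[(i)]
\item If $F(g_i)=0$ for all $i$, then $F(g)=0$. In particular, conformal flatness is $C^0$-closed in every signature. So are self-duality and Bach-flatness of Riemannian four-manifolds.
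\item In Riemannian signature, for $1<p\le\infty$,
\[
\|F(g)\|_{L^p(M,g)}\le\liminf_{i\to\infty}\|F(g_i)\|_{L^p(M,g_i)}.
\]
In particular, for $n\ge4$ the Weyl energy $\cW(g)=\int_M|W|^{n/2}\,dV_g$ is $C^0$ lower semicontinuous.
\end{enumerate}
\end{corollary}

Two examples explain the hypotheses. Let $v=i^{-1}\sin(ix_1)$ and
\[
g_i=dx_1^2+e^{2v}dx_2^2+e^{-2v}dx_3^2+dx_4^2+\dots+dx_n^2 .
\]
These metrics tend to the flat one, while
\[
\Scal=-2\cos^2(ix_1),\qquad W_{2323}=\Big(1-\tfrac{2}{(n-1)(n-2)}\Big)\cos^2(ix_1).
\]
So the exception in (c) is necessary, and the bound on $W(g_i)$ cannot be dropped. Next, for $n\ge4$ the metric $dx_1^2+f(x_1)^2dx_2^2+dx_3^2+\dots+dx_n^2$ has $|W|=c_n|f''/f|$ with $c_n>0$. Approximate a non-affine $f$ by piecewise affine functions, smoothed on sufficiently short intervals. Then $W(g_i)\to0$ in $L^p_{\rm loc}$ for all $p<1$, although $W(g)\ne0$. Hence the threshold in Corollary \ref{cor}(ii) for $W$ is $p=1$, and not the scaling exponent $n/2$. We do not decide the endpoint $p=1$.

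Our second result concerns (ii) in dimension four. Kobayashi \cite{kobayashi} conjectured that the Einstein product metric minimizes $\cW$ on $S^2\times S^2$, and proved its stability by computing the second variation. Gursky \cite{gursky} proved that a K\"ahler--Einstein metric of positive scalar curvature minimizes $\cW$ among conformal classes of positive Yamabe constant, with equality only for classes containing such a metric. LeBrun \cite{lebrun} proved the inequality for classes of symplectic type. We impose neither condition on the competitor.

\begin{theorem}\label{thm:min}
Let $(M,\bar g)$ be a closed oriented Bach-flat Riemannian four-manifold. There are $\eps,C>0$ such that the following holds for every smooth metric $g$ with $\|g-\bar g\|_{C^0}\le\eps$.
\begin{enumerate}[(i)]
\item There is a smooth metric $\hat g$ with
\[
\|\hat g-\bar g\|_{C^4}\le C\|g-\bar g\|_{C^0},\qquad \cW(\hat g)\le\cW(g).
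\]
If $\cW(\hat g)=\cW(g)$, then $\hat g$ is conformally diffeomorphic to $g$.
\item If $\bar g$ is K\"ahler--Einstein with positive scalar curvature, then $\cW(g)\ge\cW(\bar g)$. Equality forces $g$ to be conformal to a K\"ahler--Einstein metric.
\end{enumerate}
\end{theorem}

Every $C^0$ neighbourhood contains metrics of negative scalar curvature \cite{lohkamp}, so (ii) goes beyond the range of Gursky's theorem. We make no claim about metrics far from $\bar g$.

As in \cite{bamler}, we smooth the metrics by a parabolic flow. For Theorem \ref{thm:main} the flow is built from the deformation complex of $F$. It is parabolic in every signature, and $F$ obeys a linear homogeneous equation along it. We solve the flow in Carleson measure spaces, following Koch and Tataru \cite{kt} and Koch and Lamm \cite{kl}. The main step is to show that the solution operator of the linear equation is close to a constant coefficient semigroup on $L^p$, although its coefficients can be as large as $\eps/t$.

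Section 2 contains the algebraic preparations, and Section 3 constructs the flow. Theorems \ref{thm:main} and \ref{thm:min} are proved in Sections 4 and 5. The letter $C$ denotes constants that can change between occurrences. They never depend on derivatives of the initial metric.

\section{Preliminaries}

We work on $\R^n$ with $g=\eta+h$, where $\eta$ is a fixed diagonal matrix with entries $\pm1$. Norms, adjoints and $\nabla$ are Euclidean, whatever the signature of $\eta$. Component indices are usually suppressed.

\subsection{Elliptic curvature tensors}

An \emph{operator of weight $k$} is a finite sum of terms
\[
a(h)\,\partial^{\alpha_1}h\cdots\partial^{\alpha_l}h\;\partial^\alpha,\qquad |\alpha_1|+\dots+|\alpha_l|+|\alpha|=k,
\]
with $a$ real analytic near $0$. Its \emph{flat part} is obtained by setting $h\equiv0$. Weights add under composition and are preserved by taking adjoints. An \emph{expression of weight $k$} is defined in the same way, without $\partial^\alpha$.

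Let $F$ be a tensor, or a tuple of tensors, natural under orientation preserving diffeomorphisms. Suppose that $F(\eta+h)$ is an expression of weight $k\ge1$ with values in a fixed space $V$ of tensors. Put $K_gX=\Lie_Xg$. If $F$ is conformally covariant, that is $F(e^ug)=e^{wu}F(g)$, put instead
\[
K_g(X,Y)=\Lie_Xg+(\partial_jY^j)g .
\]
The linearization $F'_g$ is an operator of weight $k$, and
\begin{equation}\label{eq:cov}
F_g'K_g(X,Y)=\Lie_XF(g)+w(\partial_jY^j)F(g),
\end{equation}
with $Y$ omitted in the first case.

We call $F$ \emph{elliptic} if there is an operator $D_g$ of some weight with $D_gF(g)=0$, such that the flat parts $K,L,D$ of $K_g,F'_g,D_g$ satisfy
\begin{equation}\label{eq:exact}
\ker L(\xi)=\im K(\xi),\qquad \ker D(\xi)=\im L(\xi)\qquad\text{for all }\xi\in\R^n\setminus\{0\}.
\end{equation}
Symbols are obtained by replacing $\partial$ with $\xi$. The inclusions $\supset$ follow by linearizing the identities. Several identities can be collected in one $D_g$, after applying powers of $\nabla$ to equalize their weights. We always include the algebraic symmetries, trace conditions and duality conditions of $F$, which have weight zero.

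\begin{lemma}\label{la:examples}
The tensors in Theorem \ref{thm:main}(a),(b) are elliptic. In Riemannian signature, so are $\Ric$, its trace-free part, $(\Scal,W)$ for $n\ge4$, and $(\Scal,W^\pm)$ for $n=4$.
\end{lemma}

\begin{proof}
For (a) we use double forms $\Lambda^{p,q}=\Lambda^p\otimes\Lambda^q$, multiplied by wedging in each factor. Multiplication by $\eta\in\Lambda^{1,1}$ is injective on $\Lambda^{p,q}$ if $p+q<n$, see \cite{kulkarni}. By complexification this holds in all signatures. Write $\xi=\xi\otimes1$, $\bar\xi=1\otimes\xi$ and $\Alt(\alpha\otimes\beta)=\alpha\wedge\beta$. The following facts do not involve $\eta$, so they also hold for null $\xi$.
\begin{enumerate}[(1)]
\item A symmetric $h\in\Lambda^{1,1}$ with $\xi\bar\xi h=0$ has the form $\xi\otimes v+v\otimes\xi$.
\item A symmetric $R\in\Lambda^{p,p}$ with $\xi R=0$ equals $\xi\bar\xi R'$ with $R'$ symmetric.
\item If $\mathsf C\in\Lambda^{2,1}$, $\xi\mathsf C=0$ and $\Alt\mathsf C=0$, then $\mathsf C=\xi A$ with $A$ symmetric.
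\end{enumerate}
The first two are clear in a basis containing $\xi$. For the third, write $\mathsf C=\xi A$. Then $\xi\wedge\Alt A=0$, so $\Alt A=\xi\wedge v$, and we replace $A$ by $A-\xi\otimes v$.

Up to a constant factor, which we ignore, the linearized curvature tensor has symbol $\xi\bar\xi h$. So (1), (2) and the second Bianchi identity show that $\Rm$ is elliptic.

Write $\Rm=W+Ag$ and $\mathsf C=d^gA$. Here $A$ is the Schouten tensor, $\mathsf C$ is the Cotton tensor, and $d^g$ is the covariant exterior derivative. Then
\begin{equation}\label{eq:bianchi}
d^gW+\mathsf Cg=0,\qquad d^g\mathsf C=A*W,\qquad \Alt\mathsf C=0,
\end{equation}
where $*$ denotes a contraction. The second identity is the Ricci identity for $A$, in which the contribution of $Ag$ cancels in the cyclic sum. For $n\ge4$, $\mathsf C$ is a constant multiple of the divergence of $W$, and we read \eqref{eq:bianchi} as linear identities for $W$. For $n=3$ we have $W=0$ and read them as identities for $\mathsf C$.

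Suppose $L(\xi)h=0$. Then $\xi\bar\xi h=A\eta$ with $A$ symmetric, and $\xi A=0$. For $n=3$ the last equation is the hypothesis. For $n\ge4$ it follows from $(\xi A)\eta=0$ by injectivity. By (2), $A=c\,\xi\bar\xi$, and (1) applied to $h-c\eta$ gives $h\in\im K(\xi)$.

An element of $\ker D(\xi)$ satisfies $\xi W+\mathsf C\eta=0$, $\xi\mathsf C=0$ and $\Alt\mathsf C=0$. By (3), $\mathsf C=\xi A$ with $A$ symmetric. By (2), $W+A\eta=\xi\bar\xi h$ with $h$ symmetric. Since $W$ is trace-free, $W$ and $\mathsf C$ are the linearized Weyl and Cotton tensors of $h$. This proves (a).

In Riemannian signature we may take $\xi=e_1$. Modulo the tensors in (1), $h$ is a symmetric tensor on $e_1^\perp$. Let $h^\circ$ be its trace-free part there. For $a,b\ge2$ the linearized tensors satisfy
\[
\Ric_{ab}=h_{ab},\quad \Ric_{1a}=0,\quad \Ric_{11}=\tr h,\quad \Scal=2\tr h,\quad W_{1a1b}=\tfrac{n-3}{n-2}h^\circ_{ab},
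\]
and $W$ depends only on $h^\circ$.

For $n=4$, the reflection $e_1\mapsto-e_1$ fixes $h$ and interchanges $W^+$ and $W^-$. So each map $h^\circ\mapsto W^\pm$ is injective, hence bijective between five-dimensional spaces. The algebraic identities therefore suffice.

The obstruction tensor is conformally covariant, symmetric, trace-free and divergence-free. It has weight $n$ in our sense, and its leading term is a nonzero multiple of $\Delta^{n/2-2}$ applied to the double divergence of $W$ \cite{gh}. Its symbol is thus a nonzero multiple of $h\mapsto h^\circ$, which gives \eqref{eq:exact}.

For $\Ric$, the symbol of the contracted Bianchi identity imposes $T_{1a}=0$ and $T_{11}=\sum_aT_{aa}$. These equations describe the image found above. For the trace-free Ricci tensor $T$ we use $d\operatorname{div}T=0$, whose symbol imposes $T_{1a}=0$. The map $h\mapsto T$ is injective because $n\ne2$, and both spaces have dimension $n(n-1)/2$. Finally, the two pairs are elliptic because $\tr h$ and $h^\circ$ are independent.
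\end{proof}

We will prove the conclusion of Theorem \ref{thm:main} for every elliptic $F$. This includes (c): treat each non-scalar component separately, and pair the scalar component, if present, with any other component.

The next lemma uses the Moore--Penrose inverse of a symbol in the same way as Rai\c t\u a \cite{raita}.

\begin{lemma}\label{la:homotopy}
Let $F$ be elliptic. There are a homogeneous polynomial $P$ of degree $2m\ge2k$, positive on $\R^n\setminus\{0\}$, and homogeneous constant coefficient differential operators $Q_1,Q_2,Q_3$ such that the scalar operator $\cP=(-1)^mP(\partial)$ satisfies
\begin{equation}\label{eq:homotopy}
\cP=KQ_1+Q_2L\quad\text{on symmetric tensors},\qquad \cP=LQ_2+Q_3D\quad\text{on }V.
\end{equation}
\end{lemma}

\begin{proof}
The ranks of $K(\xi),L(\xi),D(\xi)$ are lower semicontinuous, and consecutive ones have constant sum by \eqref{eq:exact}. Hence they are constant for $\xi\ne0$. Let $T$ be one of these matrices, of rank $r$. Let $z^r+c_1z^{r-1}+\dots+c_r$ be the characteristic polynomial of $TT^*$ with its zero roots removed. The Moore--Penrose inverse is
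\[
T^\dagger=-c_r^{-1}T^*\big((TT^*)^{r-1}+c_1(TT^*)^{r-2}+\dots+c_{r-1}\big).
\]
So $p_T=(-1)^rc_r$ is a positive homogeneous polynomial, and $p_TT^\dagger$ is polynomial. If $r=0$, put $p_T=1$. By \eqref{eq:exact},
\[
I=KK^\dagger+L^\dagger L,\qquad I=LL^\dagger+D^\dagger D .
\]
Multiply by $(-1)^mP$, where $P=p_Kp_Lp_D$.
\end{proof}

\subsection{Classical estimates}

Throughout, $\tau=t^{1/(2m)}$. The kernel $b$ of $S(t)=e^{-t\cP}$ has integral one and satisfies
\begin{equation}\label{eq:kernel}
|\nabla^jb(x,t)|\le C_{j,N}\,\tau^{-n-j}e^{-N|x|/\tau}\qquad\text{for all }j,N.
\end{equation}
More generally, consider a uniformly parabolic system of order $2m$ on a bounded time interval. Suppose that its coefficients are bounded, continuous and uniformly H\"older in $x$, and that the leading ones are uniformly Lipschitz in $t$. Then its fundamental matrix obeys \eqref{eq:kernel} with $j=0$, with constants depending only on these bounds. If the coefficients are smooth with bounded derivatives, then smooth solutions with bounded derivatives are unique. Solutions with data in $C_c^\infty$ then decay in $x$, with all derivatives, faster than any exponential. See \cite[Chapter 9]{friedman}.

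Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and let $f^\#(x)$ be the supremum of the mean oscillations of $f$ over balls centred at $x$. We use the Carleson embedding theorem and the Fefferman--Stein inequality
\[
\|f\|_{L^q}\le C_q\|f^\#\|_{L^q},\qquad f\in L^q,\quad 1<q<\infty,
\]
see \cite[Chapters II and IV]{stein}.

\section{Well-posedness for uniformly small data}

Put $\Gamma u=\sum_{j=1}^m\tau^j|\nabla^ju|$ and
\[
[f]_T^2=\sup_{x\in\R^n,\ 0<r^{2m}\le T}\ r^{-n}\int_0^{r^{2m}}\!\!\int_{B(x,r)}|f|^2\,dy\,\frac{dt}t .
\]
Let $X_T$ be the Banach space of continuous functions on $\R^n\times(0,T]$ with finite norm
\[
\|u\|_{X_T}=\sup_{0<t\le T}\|u(\tau\,\cdot,t)\|_{C^{2m,1/2}(\R^n)}+[\Gamma u]_T .
\]
We drop the index when $T=1$. The rescaling $u\mapsto u(x_0+r\,\cdot,r^{2m}\,\cdot)$ maps $X_{r^{2m}}$ isometrically to $X$. In particular, it does not increase the $X$ norm if $r\le1$.

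\subsection{Basic estimates for the linear equation}

A function $\nu$ on $\R^n\times(0,1]$ is \emph{admissible} if $\tau\le\nu\le C_0$ and $[\nu]\le C_0$. We fix $C_0=C_0(n,m)$ so large that $\tau^{1/2}$ is admissible, as is $\tau+\Gamma h$ whenever $\|h\|_X\le1$. Averages of admissible functions are admissible. For a function $u$ and a given representation $f=\sum_{|\beta|\le m}\partial^\beta f_\beta$, set
\[
|u|_\nu=\nu|u|+\Gamma u,\qquad |f|_\nu^*=t\Big(\nu^{-1}|f_0|+\sum_{\beta\ne0}\tau^{-|\beta|}|f_\beta|\Big).
\]
Let $H=L^2(\R^n\times(0,1),dx\,dt/t)$ and $Gf(t)=\int_0^tS(t-s)f(s)\,ds$.

\begin{lemma}\label{la:energy}
There are $\kappa,C>0$ with the following property. Let $\nu$ be admissible, and let $\phi(x)$ be smooth with $|\nabla^j\phi|\le\kappa$ for $1\le j\le2m$. Then $u=S(\cdot)u_0+Gf$ satisfies
\[
\sup_{0<t\le1}\|e^\phi u(t)\|_{L^2}+\big\|e^\phi|u|_\nu\big\|_H\le C\|e^\phi u_0\|_{L^2}+C\big\|e^\phi|f|_\nu^*\big\|_H .
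\]
The same estimate holds for the backward solution
\[
u(t)=S(1-t)u_0+\int_t^1S(s-t)f(s)\,ds.
\]
\end{lemma}

\begin{proof}
By density we may take $u_0$ and $f_\beta$ smooth and compactly supported. Then the left side is finite.

First let $\phi=0$. Put $\Lambda_0(t)=\nu(\cdot,t)$ and $\Lambda_i(t)=\tau^i\nabla^i$ for $1\le i\le m$. We claim that
\begin{equation}\label{eq:hom}
\|\Lambda_i(t)S(|t-t_0|)v\|_H\le C\|v\|_{L^2}\qquad\text{for all }t_0\in[0,1].
\end{equation}
For $i\ge1$ this follows from Plancherel's theorem, because $\int_0^\infty s^{i/m-1}e^{-c|s-s_0|}ds$ is bounded uniformly in $s_0\ge0$. For $i=0$, use $\nu\le C_0$ when $t_0/2\le t\le2t_0$. For other $t$ we have $|t-t_0|\ge t/2$. There the nontangential maximal function of $S(|t-t_0|)v$ is at most $C\mathcal Mv$, and Carleson embedding applies.

Estimate \eqref{eq:hom} controls the free solution, and its dual controls the $L^\infty_tL^2_x$ norms of both Duhamel integrals. It remains to bound on $H$ the operators
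\[
T_{ij}v(t)=\int_0^t\Lambda_i(t)S(t-s)\Lambda_j(s)^*v(s)\,\frac{ds}s,\qquad 0\le i,j\le m.
\]
Their adjoints then handle the backward problem. An operator valued kernel is bounded on $H$ if its norm on $L^2(\R^n)$ is at most a function of $\sigma=s/t$ that is integrable against $d\sigma/\sigma$. There are four cases.

If $j\ge1$ and $i+j<2m$, the kernel has norm at most $C\sigma^{j/2m}(1-\sigma)^{-(i+j)/2m}$, which suffices.

If $i=j=m$, the claim is that $\nabla^{2m}G$ is bounded on $L^2(dx\,dt)$. This follows from Plancherel's theorem in $x$ and Young's inequality in $t$.

If $j=0$ and $i\ge1$, we use a splitting as in \cite{af} and subtract the operator
\[
v\mapsto\Lambda_i(t)S(t)\int_0^1S(s)\Lambda_0(s)v(s)\,\frac{ds}s .
\]
It is bounded by \eqref{eq:hom} and its dual. For $s<t$ the remaining kernel contains $S(t-s)-S(t+s)$ and has norm at most $C\sigma(1-\sigma)^{-i/2m}$. For $s>t$ its norm is at most $C\sigma^{-i/2m}$.

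If $i=j=0$, the part $t/2<s<t$ is bounded since $\nu\le C_0$. Let $e_t(x)=\tau^{-n}e^{-|x|/\tau}$. For $s<t/2$ we have $|b(\cdot,t-s)|\le Ce_t\le C\,e_t*e_s$. So this part is pointwise at most $CJJ^*|v|$, where $Jw=\nu\,(e_t*w)$. The operator $J:L^2\to H$ is bounded by Carleson embedding.

Now let $\phi$ be general. Write each derivative in $\cP$ as a product of two derivatives of order $m$. This shows that $R=e^\phi\cP e^{-\phi}-\cP$ is a sum of terms $\partial^\beta(c_{\beta\gamma}\partial^\gamma\,\cdot)$ with $|\beta|,|\gamma|\le m$ and $|c_{\beta\gamma}|\le C\kappa$. Since $\tau\le\min(1,\nu)$, the Leibniz rule gives
\[
|Rv|^*_\nu\le C\kappa|v|_\nu,\qquad |e^\phi f|^*_\nu\le Ce^\phi|f|^*_\nu,\qquad e^\phi|u|_\nu\le C|e^\phi u|_\nu .
\]
Apply the unweighted estimate to $e^\phi u$, and absorb the term containing $R$ by choosing $\kappa$ small.
\end{proof}

Fix $\rho(x)=c\exp(-2\kappa'\sqrt{1+|x|^2})$ of integral one, with $\kappa'>0$ so small that $e^{2\phi}=\rho$ is allowed in Lemma \ref{la:energy}. The next proof combines a localized $L^2$ estimate with a splitting of the Duhamel integral at half time, as is done for fourth-order equations in \cite{wang,limelcher}.

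\begin{lemma}\label{la:X}
For admissible $\nu$,
\[
\|S(\cdot)u_0+Gf\|_X\le C\Big(\|u_0\|_{L^\infty}+\big[|f|^*_\nu\big]+\sup_{0<t\le1}t\,\|f(\tau\,\cdot,t)\|_{C^{0,1/2}}\Big).
\]
\end{lemma}

\begin{proof}
Translations and rescalings with $r\le1$ preserve the upper bounds on $\nu$. The lower bound can be restored by replacing $\nu$ with $\max(\nu,\tau)$, which only decreases $|f|_\nu^*$ and at most doubles $C_0$. So it suffices to bound the Carleson integral over $B(0,1)\times(0,1)$ and the H\"older norm at $t=1$.

The first bound follows from Lemma \ref{la:energy} with $e^{2\phi}=\rho$, by summing over unit balls.

For the second, \eqref{eq:kernel} controls $S(1)u_0$. Since $|f_\beta|\le\nu|f|_\nu^*/t$, the Cauchy--Schwarz inequality gives
\[
\sup_y\int_0^1\!\!\int_{B(y,1)}|f_\beta|\,dx\,dt\le[\nu]\,\big[|f|_\nu^*\big].
\]
Together with \eqref{eq:kernel}, this bounds every derivative of $\int_0^{1/2}S(1-s)f(s)\,ds$. On the Littlewood--Paley block of frequency $2^j\ge1$, the operator $S(1-s)$ has $L^\infty$ norm at most $C\exp(-c(1-s)2^{2mj})$. Integration over $1/2<s<1$ therefore gains $2^{-2mj}$, and maps $L^\infty_tC^{0,1/2}$ to $C^{2m,1/2}$.
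\end{proof}

\subsection{Existence and regularity}

All nonlinear terms are handled by one estimate.

\begin{lemma}\label{la:product}
Let $\Pi=\partial^{\alpha_1}h_1\cdots\partial^{\alpha_l}h_l\,\partial^\alpha u$, where $l\ge1$ and the orders, which may be zero, add up to $2m$. Suppose that $\|h_i\|_X\le1$ and $\Gamma h_i\le l\nu$ for an admissible $\nu$. Then $\Pi$ has a representation with
\[
|\Pi|_\nu^*\le C^l|u|_\nu .
\]
Moreover, for arbitrary $h_i,u\in X$,
\begin{equation}\label{eq:multi}
\|G\Pi\|_X\le C^l\|h_1\|_X\cdots\|h_l\|_X\|u\|_X .
\end{equation}
\end{lemma}

\begin{proof}
At most one of the $l+1$ factors has order greater than $m$. If there is one, write it as $\partial^\gamma v$, where $v$ has order $m$. Let $A$ be the product of the other factors, and use
\[
A\,\partial^\gamma v=\sum_{\beta\le\gamma}(-1)^{|\gamma-\beta|}\binom\gamma\beta\partial^\beta\big(v\,\partial^{\gamma-\beta}A\big).
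\]
In all cases $\Pi=\sum_{|\beta|\le m}\partial^\beta f_\beta$, where $f_\beta$ is a sum of at most $C^l$ products of total order $2m-|\beta|$, and each factor has order at most $m$.

Distribute $t\tau^{-|\beta|}$ among the factors according to their orders. A factor coming from $h_i$ is then at most $1$, and it is at most $l\nu$ if it is differentiated. If $\beta\ne0$, at least one factor is differentiated, so the product is at most $l|u|_\nu$. If $\beta=0$, at least two are, so it is at most $l^2\nu|u|_\nu$. This proves the first claim.

For \eqref{eq:multi}, normalize the $h_i$ and take $\nu=\tau+l^{-1}\sum_i\Gamma h_i$. Then $[|u|_\nu]\le C\|u\|_X$. Since $C^{0,1/2}$ is an algebra, Lemma \ref{la:X} gives the result.
\end{proof}

For an elliptic tensor $F$ we define the flow
\begin{equation}\label{eq:flow}
\partial_tg=-Q_2F(g)-K_gQ_1h,\qquad g=\eta+h,\qquad h(0)=h_0 .
\end{equation}

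\begin{proposition}\label{prop:flow}
There is $\eps_0>0$ such that, for every $h_0\in C_c^\infty$ with $\|h_0\|_{L^\infty}\le\eps_0$, problem \eqref{eq:flow} has a solution that is smooth, with all derivatives bounded, on $\R^n\times[0,1]$. These solutions satisfy
\begin{equation}\label{eq:lip}
\|h\|_X\le C\|h_0\|_{L^\infty},\qquad \|h-h'\|_X\le C\|h_0-h_0'\|_{L^\infty}.
\end{equation}
\end{proposition}

\begin{proof}
The right side of \eqref{eq:flow} is an expression of weight $2m$, and its linear part is $-\cP h$ by \eqref{eq:homotopy}. So the equation reads $\partial_th+\cP h=N(h)$. Expand the coefficients in power series. Then $N(h)$ is a series of products as in Lemma \ref{la:product}, whose factors are derivatives of components of $h$. The coefficients of the products with $l+1$ factors have total size at most $C^l$.

By \eqref{eq:multi}, $h\mapsto GN(h)$ is analytic near $0\in X$ and vanishes there to second order. The inverse function theorem gives a unique small solution of $h=S(\cdot)h_0+GN(h)$. It depends smoothly on $h_0\in L^\infty$ and satisfies \eqref{eq:lip}.

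For regularity we use the parameter trick, as in \cite{kl}. The map $y\mapsto h_0(\cdot+y)$ is smooth into $L^\infty$, and the solution map commutes with translations. Hence $y\mapsto h(\cdot+y,\cdot)$ is smooth into $X$. So all spatial derivatives of $h$ are bounded on $\R^n\times(0,1]$. The integral equation now gives smoothness in time up to $t=0$.
\end{proof}

The bounds on derivatives up to $t=0$ depend on the derivatives of $h_0$. We use them only qualitatively.

\section{Weak continuity of curvature}

\subsection{Main idea}

Let $g(t)$ be given by Proposition \ref{prop:flow}, with $\|h_0\|_{L^\infty}\le\eps$. Write $F(t)=F(g(t))$ and $(X,Y)=Q_1h$. By \eqref{eq:cov} and $D_gF(g)=0$,
\[
\partial_tF+F_g'Q_2F+Q_3D_gF+\Lie_XF+w(\partial_jY^j)F=0 .
\]
The operator acting on $F$ has weight $2m$, and its flat part is $LQ_2+Q_3D=\cP$. Thus
\begin{equation}\label{eq:lin}
\partial_tF+\cP F+E_hF=0,
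\end{equation}
where $E_h$ has weight $2m$ and zero flat part. For small $\eps$ this is a uniformly parabolic linear system for $V$-valued functions. Let $U(t,s)$ be its solution operator, so that $F(t)=U(t,0)F(0)$.

For $t>0$, the tensor $F(t)$ depends continuously on $h_0$ in the uniform norm, by \eqref{eq:lip}. We show that $U(t,0)$ is close to $S(t)$ on $L^p$, uniformly in $t$. This transfers the continuity to $S(t)F(0)$, up to a small error.

\subsection{The linear operator $U(t,0)$}

The following proof combines a Campanato iteration with the sharp function method for $L^q$ estimates, cf.\ Iwaniec \cite{iwaniec}.

\begin{proposition}\label{prop:Lp}
For $1<p<2$ there are $\eps_p,\theta,C>0$ such that, if $\eps\le\eps_p$,
\[
\|U(t,0)-S(t)\|_{L^p\to L^p}\le C\eps^\theta\qquad\text{for }0<t\le1 .
\]
\end{proposition}

\begin{proof}
By scaling we may take $t=1$. For $\psi\in C_c^\infty$, let $\Phi(t)=U(1,t)^*\psi$. It solves
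\[
-\partial_t\Phi+\cP\Phi=-E_h^*\Phi,\qquad\Phi(1)=\psi,
\]
and decays rapidly in $x$.

\emph{Step 1: $L^2$ estimates.} We may assume $h\ne0$. Put $\nu=\tau+\Gamma h/\|h\|_X$. The operator $E_h^*$ has zero flat part, so every term of its power series contains a factor of $h$. Lemma \ref{la:product} gives
\[
|E_h^*\Phi|^*_\nu\le C\eps|\Phi|_\nu .
\]
Apply the backward estimate of Lemma \ref{la:energy}. The norm $\|e^\phi|\Phi|_\nu\|_H$ is finite, so absorption bounds it by $C\|e^\phi\Phi(1)\|_{L^2}$. Applying the lemma to the Duhamel term alone then gives
\[
\big\|e^\phi\big(\Phi(t)-S(1-t)\Phi(1)\big)\big\|_{L^2}\le C\eps\|e^\phi\Phi(1)\|_{L^2},\qquad 0\le t\le1 .
\]
With $\phi=0$ we obtain
\begin{equation}\label{eq:L2}
\|U(1,0)^*-S(1)\|_{L^2\to L^2}\le C\eps .
\end{equation}
Let $\|v\|_{x,r}^2=r^{-n}\int|v(y)|^2\rho((y-x)/r)\,dy$ and $\Phi_r=\Phi(r^{2m})$. The same argument after rescaling, with $e^{2\phi}=\rho$, gives
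\begin{equation}\label{eq:step}
\|\Phi(t)-S(r^{2m}-t)\Phi_r\|_{x,r}\le C\eps\|\Phi_r\|_{x,r},\qquad 0\le t\le r^{2m}\le1 .
\end{equation}

\emph{Step 2: oscillation.} Put $f=\Phi(0)$ and $\mathcal M_2v=(\mathcal M|v|^2)^{1/2}$, so that $\|v\|_{x,r}\le C\mathcal M_2v(x)$. We claim that
\begin{equation}\label{eq:sharp}
f^\#\le C\mathcal M_2\psi+C\eps\,\mathcal M_2f .
\end{equation}
Fix $x$. Let $\omega(r)=\min_{c\in V}\|\Phi_r-c\|_{x,r}$, attained at $c_r$. For $t\le r^{2m}$, the operator $S(t)$ preserves constants and is bounded in $\|\cdot\|_{x,r}$. So \eqref{eq:step} at $t=0$ gives
\begin{equation}\label{eq:osc}
\|f-c_r\|_{x,r}\le C\omega(r)+C\eps\|\Phi_r\|_{x,r}.
\end{equation}
We have $\|\Phi_r\|_{x,r}\le\omega(r)+\|f\|_{x,r}+\|f-c_r\|_{x,r}$. For small $\eps$ it follows that
\begin{equation}\label{eq:size}
\|\Phi_r\|_{x,r}\le C\omega(r)+C\mathcal M_2f(x).
\end{equation}

Let $0<\lambda\le1/2$ and $v=S(r^{2m}-(\lambda r)^{2m})(\Phi_r-c_r)$. By \eqref{eq:kernel} and the Cauchy--Schwarz inequality,
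\[
|\nabla v(y)|\le Cr^{-1}e^{\kappa'|y-x|/r}\omega(r),\qquad\text{hence}\qquad\|v-v(x)\|_{x,\lambda r}\le C\lambda\omega(r).
\]
Also $\|\cdot\|_{x,\lambda r}\le\lambda^{-n/2}\|\cdot\|_{x,r}$. Thus \eqref{eq:step} at $t=(\lambda r)^{2m}$ and \eqref{eq:size} yield
\[
\omega(\lambda r)\le C\lambda\omega(r)+C\lambda^{-n/2}\eps\big(\omega(r)+\mathcal M_2f(x)\big).
\]
Fix $\lambda$ small and then take $\eps$ small. We get $\omega(\lambda r)\le\frac12\omega(r)+C\eps\mathcal M_2f(x)$. Since $\omega(1)\le C\mathcal M_2\psi(x)$, iteration gives
\[
\omega(\lambda^j)\le C\mathcal M_2\psi(x)+C\eps\mathcal M_2f(x)\qquad\text{for all }j\ge0.
\]
By \eqref{eq:osc} and \eqref{eq:size}, the same bound holds for the mean oscillation of $f$ on $B(x,\lambda^j)$, and hence on $B(x,r)$ for all $r\le1$.

For $r\ge1$ we use $\|f\|_{z,1}\le C\|\psi\|_{z,1}$, which follows from \eqref{eq:step}. It gives
\[
\int_{B(x,r)}|f|^2\le C\int_{B(x,r)}\|f\|_{z,1}^2\,dz\le C\int_{B(x,r)}\rho*|\psi|^2\le Cr^n\mathcal M_2\psi(x)^2 .
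\]
This proves \eqref{eq:sharp}.

\emph{Step 3: interpolation.} Let $q=2p'$, where $p'>2$ is the dual exponent of $p$. By \eqref{eq:sharp}, the Fefferman--Stein inequality and the maximal theorem,
\[
\|f\|_{L^q}\le C_q\|\psi\|_{L^q}+C_q\eps\|f\|_{L^q}.
\]
The left side is finite. So $\|U(1,0)^*\|_{L^q\to L^q}\le2C_q$ for small $\eps$. Interpolation with \eqref{eq:L2} gives $\|U(1,0)^*-S(1)\|_{L^{p'}\to L^{p'}}\le C\eps^\theta$, and duality finishes the proof.
\end{proof}

\subsection{Localization}

Cutting off a metric creates curvature that we cannot bound. We show that this curvature has negligible influence in the interior. Write $B_a=B(0,a)$, and fix $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$.

\begin{lemma}\label{la:local}
Let $1<p<2$ and $\eps\le\eps_p$, and put $A=\|\chi F(0)\|_{L^p}$. There is $t_*>0$, independent of $h_0$, such that for $0<t\le t_*$
\[
\|F(t)-S(t)(\chi F(0))\|_{L^p(B_1)}\le C\eps^\theta A+Ct(1+A).
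\]
\end{lemma}

\begin{proof}
Let $Z(t)=F(t)-U(t,0)(\chi F(0))$. By Proposition \ref{prop:Lp} it suffices to show that $|Z(t)|\le Ct(1+A)$ on $B_1$.

Rescale $[t,2t]$ to $[1,2]$. The bound on $\|h\|_X$ controls the coefficients of \eqref{eq:lin} in $C^{0,1/2}$ in $x$. By \eqref{eq:flow} it also controls the time derivatives of the leading coefficients. Hence the kernel of $U(2t,t)$ is at most $C\tau^{-n}e^{-|x-y|/\tau}$, with $C$ independent of $t$ and $h_0$.

We have $|F(t)|\le C\tau^{-k}$ and $U(t,0)=U(t,t/2)U(t/2,0)$. The kernel bound and Proposition \ref{prop:Lp} give
\[
\|Z(t)\|_{L^\infty}\le C\tau^{-k-n}(1+A).
\]
Put $t_j=2^{-j}t$, $\tau_j=t_j^{1/(2m)}$ and $a_j=1+\sum_{i=1}^j\tau_i^{1/2}$. Choose $t_*$ so that all $a_j\le3/2$. For $z_j=\sup_{B_{a_j}}|Z(t_j)|$, the kernel bound yields
\[
z_{j-1}\le C_1z_j+C\exp\big(-\tfrac12\tau_j^{-1/2}\big)\tau_j^{-k-n}(1+A)\le C_1z_j+C_Nt_j^N(1+A)
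\]
for every $N$. Fix $N\ge1$ with $2^N>2C_1$. Iteration gives $z_0\le C_1^jz_j+Ct^N(1+A)$ for all $j$.

The function $Z$ is smooth up to $t=0$, solves \eqref{eq:lin}, and vanishes initially on $B_2$. So all its time derivatives vanish on $B_2\times\{0\}$. Hence $C_1^jz_j\to0$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{la:examples} and the remark after it, we may assume that $F$ is elliptic. We may also assume $1<p<2$ and work in a chart. Every subsequence has a further subsequence along which
\[
F(g_i)-F(g_i')\rightharpoonup\Theta\ \text{ in }L^p_{\rm loc},\qquad \big(|F(g_i)|^p+|F(g_i')|^p\big)dx\rightharpoonup\mu
\]
for a Radon measure $\mu$. It suffices to prove that $\Theta=0$.

Almost every point is a Lebesgue point of $\Theta$ at which $\mu$ has finite upper density. Fix such a point. An orientation preserving affine change of coordinates keeps these properties. So we may assume that the point is $0$ and that $g(0)=\eta$.

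Given $0<\eps\le\eps_p$, take $r$ so small that $|g-\eta|\le\eps/2$ on $\overline B_{4r}$. Let $\zeta\in C_c^\infty(B_4)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_3$. For large $i$ we run \eqref{eq:flow} from
\[
h_{0,i}(y)=\zeta(y)\big(g_i(ry)-\eta\big),\qquad h'_{0,i}(y)=\zeta(y)\big(g'_i(ry)-\eta\big).
\]
Let $F_i(t)$ and $\tilde F_i(t)$ be the tensors $F$ along the two flows. On $B_3$ their initial values are $r^kF(g_i)(r\,\cdot)$ and $r^kF(g_i')(r\,\cdot)$. By \eqref{eq:lip}, $F_i(t)-\tilde F_i(t)\to0$ uniformly for each fixed $t>0$.

Apply Lemma \ref{la:local} to both flows, subtract, and let $i\to\infty$. With $A_r=r^k(r^{-n}\mu(\overline B_{3r}))^{1/p}$, weak lower semicontinuity gives
\[
r^k\big\|S(t)\big(\chi\,\Theta(r\,\cdot)\big)\big\|_{L^p(B_1)}\le C\eps^\theta A_r+Ct(1+A_r).
\]
Letting $t\to0$, we find
\[
r^{-n}\int_{B_r}|\Theta|^p\,dx\le C\eps^{\theta p}\,r^{-n}\mu(\overline B_{3r}).
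\]
Now let $r\to0$ and then $\eps\to0$. This gives $\Theta(0)=0$.
\end{proof}

\section{Minimality of the Weyl energy}

Here we use the Bach flow with a DeTurck term and a conformal term, cf.\ \cite{bh}. We apply the estimates of Section 3 with $\cP=\Delta^2$ and $m=2$.

\begin{proof}[Proof of Theorem \ref{thm:min}]
Let $\Pi_\xi$ be the orthogonal projection onto trace-free symmetric tensors on $\xi^\perp$. By the computation in Lemma \ref{la:examples}, a positive multiple $\mathcal B$ of the gradient of $\cW$ has linearization with principal symbol $|\xi|^4\Pi_\xi$. Take norms and traces with respect to $\bar g$, and put $s=|\xi|^2\tr h-h(\xi,\xi)$. Then
\[
|\xi|^4(h-\Pi_\xi h)=\xi\otimes v+v\otimes\xi+u\bar g,
\]
where
\[
v=|\xi|^2h\xi-\big(\tfrac12h(\xi,\xi)+\tfrac16s\big)\xi,\qquad u=\tfrac13|\xi|^2s .
\]
Replacing $\xi$ by the covariant derivative of $\bar g$, in any fixed order, defines linear differential operators $v(h)$ and $u(h)$. Consider the flow
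\begin{equation}\label{eq:bach}
\partial_tg_t=-\mathcal B(g_t)-\Lie_{v(h)}g_t-u(h)g_t,\qquad h=g_t-\bar g,\qquad g_0=g .
\end{equation}
It is quasilinear, $\bar g$ is stationary, and the linearization at $\bar g$ has principal symbol $-|\xi|^4$. By standard parabolic theory \cite{lunardi}, it has a smooth solution on a maximal interval $[0,T^*)$. The solution can be continued as long as $h$ stays small in $C^0$ and bounded in $C^{4,1/2}$. Since $\cW$ is invariant under diffeomorphisms and conformal changes,
\begin{equation}\label{eq:mono}
\frac d{dt}\cW(g_t)=-c\int_M|\mathcal B(g_t)|^2\,dV_{g_t},\qquad c>0 .
\end{equation}

Cover $M$ by finitely many charts in which $|\bar g_{ij}-\delta_{ij}|\le\sigma$. Let $\chi_\alpha$ be a subordinate partition of unity, and let $\tilde\chi_\alpha$ be cutoffs in the charts, equal to one near the support of $\chi_\alpha$. For $T<\min(1,T^*)$ put
\[
y(T)=\max_\alpha\|\chi_\alpha h\|_{X_T}.
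\]
Below, $C'$ may depend on the cover, while $C$ does not. Smooth cutoffs and coordinate changes are bounded on $X_T$, uniformly for $T\le1$. Hence $\|\tilde\chi_\alpha h\|_{X_T}\le C'y(T)$.

In each chart, \eqref{eq:bach} gives
\[
(\partial_t+\Delta^2)(\chi_\alpha h)=a_\alpha\nabla^4(\chi_\alpha h)+N_\alpha+R_\alpha,
\]
where $a_\alpha\in C_c^\infty$ and $|a_\alpha|\le C\sigma$. The terms $N_\alpha$ and $R_\alpha$ are series of products of $\tilde\chi_\alpha h$ and its derivatives. In $N_\alpha$ each product has at least two factors and total order four. In $R_\alpha$ it has at least one factor and total order at most three. The coefficients are smooth functions of $x$, whose $C^5$ norms grow at most geometrically in the number of factors.

A time independent function satisfies $\|a\|_{X_T}\le\|a\|_{L^\infty}+CT^{1/4}\|a\|_{C^5}$. So we may treat the coefficients as additional factors in \eqref{eq:multi}, which holds on $X_T$ by scaling. While $y=y(T)$ is small, this gives
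\[
\big\|G\big(a_\alpha\nabla^4(\chi_\alpha h)+N_\alpha\big)\big\|_{X_T}\le(C\sigma+C'T^{1/4})y+C'y^2 .
\]
Moreover, $\|R_\alpha(\tau\,\cdot,t)\|_{C^{0,1/2}}\le C't^{-3/4}y$. Rescale $T$ to $1$ and apply Lemma \ref{la:X} with $f=f_0$ and $\nu=\tau^{1/2}$. We get $\|GR_\alpha\|_{X_T}\le C'T^{1/4}y$. Altogether,
\[
y(T)\le C\|g-\bar g\|_{C^0}+(C\sigma+C'T^{1/4})y(T)+C'y(T)^2 .
\]

Choose $\sigma$, and then $T_0<1$, so that $C\sigma+C'T_0^{1/4}\le1/2$. The function $y$ is continuous, and $y(0+)\le C\|g-\bar g\|_{C^0}$. For small $\eps$, a continuity argument gives
\[
y(T)\le4C\|g-\bar g\|_{C^0}\qquad\text{for }T\le T_0,\ T<T^*.
\]
The continuation criterion now shows that $T^*>T_0$. By this bound and \eqref{eq:mono}, $\hat g=g_{T_0}$ satisfies both inequalities in (i). If the energies are equal, then $\mathcal B(g_t)\equiv0$. In that case \eqref{eq:bach} changes the metric only by diffeomorphisms and conformal factors. This proves (i).

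In case (ii), $\hat g$ has positive scalar curvature when $\eps$ is small. Gursky's theorem \cite{gursky}, stated in the introduction, then gives
\[
\cW(g)\ge\cW(\hat g)\ge\cW(\bar g).
\]
If $\cW(g)=\cW(\bar g)$, its equality case shows that $\hat g$ is conformal to a K\"ahler--Einstein metric. By (i), so is $g$.
\end{proof}

\end{document}
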